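\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathcal B}
\newcommand{\M}{\mathcal M}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\fm}{\mathfrak m}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\al}{\alpha}
\newcommand{\pa}{\partial}
\newcommand{\La}{\Lambda}
\newcommand{\supp}{\operatorname{supp}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Dispersion generalized Benjamin-Ono equations]{Global solutions for dispersion generalized Benjamin-Ono equations in negative Sobolev spaces}
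\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the equations that join Benjamin-Ono ($a=0$) to KdV ($a=1$). For $0<a<1$ and $-(1+a)/2<s<0$ we prove global a priori bounds in $H^s(\R)$, global existence for all data, and global well-posedness at a residual set of data. For $s<-(1+a)/2$ there is norm inflation at every datum. Combined with the known local theory, the bounds give global well-posedness for all data when $s>-3a/4$.
\end{abstract}
\maketitle

\section{Introduction}
The subject of this paper is the initial value problem (IVP)
\begin{equation}\label{ivp}
\begin{cases}
\pa_tu+\pa_xD_x^{1+a}u+\frac12\pa_x(u^2)=0,\\
u(x,0)=u_0(x),\qquad x\in\R,\ t\in\R.
\end{cases}
\end{equation}
All data and solutions are real valued, and $D_x^{1+a}$ multiplies the Fourier transform by $|\xi|^{1+a}$. The choices $a=0$ and $a=1$ give the completely integrable Benjamin-Ono and KdV equations. In between, the known conserved quantities are
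\[
\int u\,dx,\qquad \int u^2\,dx,\qquad \int\Big(\frac12|D_x^{s_*}u|^2+\frac16u^3\Big)dx,
\qquad\text{where } s_*=\frac{1+a}2 .
\]
None of them is at the level of a negative Sobolev norm. The low regularity theory stands as follows.

\smallskip\noindent\underline{$a=0$:} Global well-posedness was proved in $L^2$ by Ionescu and Kenig \cite{IK}, and in $H^s$, $s>-1/2$, by Killip, Laurens and Vi\c san \cite{KLV}.

\smallskip\noindent\underline{$0<a<1$:} Molinet, Saut and Tzvetkov \cite{MST} showed that Picard iteration fails in every $H^s$. Colliander, Kenig and Staffilani \cite{CKS} obtained local well-posedness, with analytic dependence, for $s\ge s_*$ in the space $F^s=\{f\in H^s: xf\in H^{s-2s_*}\}$. Herr \cite{H} reached $s>-3a/4$, globally for $s\ge0$, in the larger space $H^{(s,\varpi)}$ with norm
\[
\big\|\,|\xi|^{-\varpi}\langle\xi\rangle^{s+\varpi}\hat f\,\big\|_{L^2},\qquad \varpi=\frac1{1+a}-\frac12 .
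\]
With no condition on the low frequencies, Herr, Ionescu, Kenig and Koch \cite{HIKK} proved global well-posedness in $L^2$, and Ai and Liu \cite{AL} proved local well-posedness in $H^s$, $s>-3a/4$. We know of no global result for $s<0$ and of no existence result for $s\le-3a/4$.

\smallskip\noindent\underline{$a=1$:} For $s>-3/4$ the local theory is in \cite{KPV} and the global theory in \cite{CKSTT}. A priori bounds at lower regularity were found in \cite{L} and \cite{BK}. Killip and Vi\c san \cite{KV} proved global well-posedness in $H^{-1}$, and Molinet \cite{M} proved ill-posedness for $s<-1$.

\smallskip
In both integrable cases the theory extends down to the exponent $-s_*$. We show that $-s_*$ is also the threshold for a priori bounds and for generic well-posedness when $0<a<1$.

By \cite[Theorem 1.1]{HIKK}, every $u_0\in H^\infty$ has a unique solution $u\in C(\R;H^\infty)$. We call these the \emph{smooth solutions}.

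\begin{definition}
The IVP \eqref{ivp} is \emph{globally well-posed at} $u_0\in H^s$ if the following holds: whenever data in $H^\infty$ converge to $u_0$ in $H^s$, their solutions converge in $C([-T,T];H^s)$ for every $T$. The set of such $u_0$ is denoted by $\G^s$.
\end{definition}

For $u_0\in\G^s$ the limit does not depend on the approximating sequence, and it is a continuous function of $u_0\in\G^s$. Our main result is the following.

\begin{theorem}\label{main}
Let $a\in(0,1)$, $-s_*<s<0$ and $\nu>0$.
\begin{enumerate}
\item[(i)] There is $C=C(a,s,\nu)$ such that every smooth solution satisfies
\begin{equation}\label{apriori}
\|u(t)\|_{H^s}\le C\big((1+\|u_0\|_{H^s})^{4/a}+|t|^\nu\big)\|u_0\|_{H^s},\qquad t\in\R .
\end{equation}
\item[(ii)] For every $u_0\in H^s$ the IVP \eqref{ivp} has a solution $u\in C(\R;H^s)\cap L^2_\loc(\R^2)$, in the sense of distributions, which satisfies \eqref{apriori}.
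\item[(iii)] The set $\G^s$ is a dense $G_\delta$ subset of $H^s$ and contains $H^\infty$.
\end{enumerate}
\end{theorem}

It follows that the local theories of \cite{AL} and \cite{H} are global in their whole range.

\begin{theorem}\label{gwp}
Let $a\in(0,1)$ and $-3a/4<s<0$. Then \eqref{ivp} is globally well-posed in $H^s$, that is, $\G^s=H^s$. Moreover, for every $T$ the data-to-solution map is real analytic from $H^{(s,\varpi)}$, which contains $F^s$, to $C([-T,T];H^{(s,\varpi)})$.
\end{theorem}

The exponent in Theorem \ref{main} cannot be lowered.

\begin{theorem}\label{ill}
Let $a\in(0,1)$ and $s<-s_*$. Given $v_0\in H^s$ and $\eta>0$, there are a smooth solution $u$ and a time $t\in[0,\eta]$ with $\|u(0)-v_0\|_{H^s}<\eta$ and $\|u(t)\|_{H^s}>1/\eta$. In particular $\G^s=\emptyset$.
\end{theorem}

\begin{remark}
The complete statement one would like is that $\G^s=H^s$ for all $s\ge-s_*$. We do not prove this. The endpoint $s=-s_*$ is not treated. For $-s_*<s\le-3a/4$ we obtain existence for all data, but uniqueness (among limits of smooth solutions) and continuous dependence only on a residual set.
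\end{remark}

\begin{remark}
The threshold $-s_*$ lies above the scaling exponent $-\frac12-a$. It comes from high-high to low interactions: a wave packet of frequency $N$ and mass $\mu$ leaves behind a low frequency wave of size $\mu N^{-1-a}$. This is the mechanism of \cite{M} for KdV. See also \cite{Hur} on norm inflation with fractional dispersion.
\end{remark}

\begin{remark}
Our method comes from the work of Ifrim and Tataru on cubic defocusing equations \cite{IT1,IT4}; see \cite{IMT} for its use at low regularity. From them we take the scheme of correcting frequency localized density-flux identities and inserting them in translated interaction Morawetz functionals. That scheme builds in turn on the corrections of \cite{CKSTT} and the identities of Planchon and Vega \cite{PV}. Two further points are needed for the quadratic equation \eqref{ivp}. The high-high to low interactions are removed by means of the density-flux identities at all higher frequencies, which are constructed by downward induction. Also, the sixth order Morawetz term has the defocusing sign, because $2^{2+a}-2>2+a$ for $a>0$.
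\end{remark}

Section \ref{multi} introduces the spacetime norms and the multilinear estimates they imply. In Section \ref{dens} we construct the density-flux identities, and in Section \ref{bil} we use them to prove bilinear and $L^6$ estimates. Theorem \ref{main} is proved in Section \ref{proof}, and Theorems \ref{gwp} and \ref{ill} in Section \ref{other}. The symbol computations are in the appendix, Section \ref{app}.

\section{The multilinear estimates}\label{multi}
We write $\al=1+a$, $\om(\xi)=\xi|\xi|^\al$, $f(x)=\int e^{ix\xi}\hat f(\xi)\,d\xi$ and $f^h=f(\cdot+h)$. The multiplier with symbol $\varphi$ is $P_\varphi$. The norm of $L^p(\R\times J)$, where $J=[0,T]$, is $\|\cdot\|_p$. For $\xi\in\R^n$ put $\Sigma=\sum\xi_i$ and $\Omega=\sum\om(\xi_i)$, and let
\[
\La_n(\fm;V_1,\dots,V_n)(x)=\int e^{ix\Sigma}\,\fm(\xi)\prod_i\hat V_i(\xi_i)\,d\xi .
\]
We write $\La_n(\fm;V)$ when all entries equal $V$. For $n=2$ we have $\Omega=\Sigma q$, where
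\[
q(\xi_1,\xi_2)=\int_0^1\om'(\tau\xi_1-(1-\tau)\xi_2)\,d\tau .
\]

Let $\B$ be the algebra of Fourier transforms of finite measures on $\R^n$, normed by total variation. Let $\B^k$ consist of the functions whose derivatives of order at most $k$ are in $\B$. If $\fm\in\B$, then $\La_n(\fm)$ is an average of products of translates of its entries, with respect to a measure of mass $\|\fm\|_\B$. We use the following standard facts.
\begin{itemize}
\item Linear substitutions do not increase the norm of $\B$.
\item Reciprocals and square roots of positive elements of $\B_\loc$ are in $\B_\loc$ (Wiener-L\'evy).
\item The function $\operatorname{sgn}(\xi)|\xi|^a$ is in $\B_\loc$. Hence $|\xi|^\al$ and $q$ are in $\B^1_\loc$.
\item By Taylor's formula, an element of $\B^1_\loc$ that vanishes on a linear subspace is a combination, with coefficients in $\B_\loc$, of linear forms vanishing there.
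\end{itemize}

Fix constants $0<\delta'\ll\delta\ll\kappa\ll1$ depending only on $a$. Let $\chi$ be smooth, even, nonincreasing on $[0,\infty)$, equal to $1$ for $|\xi|\le1-2\delta$ and to $0$ for $|\xi|\ge1-\delta$. Put $P_{\le N}=P_{\chi(\cdot/N)}$. Let $\phi=\phi_0^3$, where $\phi_0\ge0$ is smooth, equal to $1$ for $|\xi-1|\le3\delta$ and to $0$ for $|\xi-1|\ge4\delta$. Let $\phi_*(\xi)=\chi((\xi-1)/\delta')$. Define
\begin{gather*}
e(u)=\|P_{\le1}u\|_{L^\infty_tL^2_x}^2,\qquad
X(u)=\sup_h\|\pa_x(P_\phi u\,\overline{P_\phi u^h})\|_2^2,\\
Y(u)=\|P_{\phi_*}u\|_6^6,\qquad Z(u)=\sup_h\|P_{\phi_*}u\,P_{\le1}u^h\|_2^2,\qquad Q=X+Y+Z .
\end{gather*}
These quantities concern frequency $1$. Frequency $\la$ is moved to $1$ by passing to the solution
\[
u_\la(x,t)=\la^{-\al}u(x/\la,t/\la^{1+\al}),
\]
which is always considered on the interval $\la^{1+\al}J$. Note that $e(u_\la)=\la^{-1-2a}\|P_{\le\la}u\|^2_{L^\infty_tL^2_x}$.

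\begin{definition}
Fix $a<b<3\le A$, and put $\theta=b-a$ and $w(\la)=\max(\la^{-b},\la^{-A})$. Let $0<\eps\le1$ and $S>0$. A smooth solution satisfies $H(\eps,S)$ if
\[
e(u_\la)\le\eps^2w(\la),\qquad Q(u_\la)\le S^2w(\la)^2\qquad\text{for all }\la>0 .
\]
\end{definition}

Since $w$ is submultiplicative, $u_\la$ then satisfies the same bounds with $\eps w(\la)^{1/2}$ and $Sw(\la)$ in place of $\eps$ and $S$. In Sections \ref{multi}--\ref{bil} implicit constants may depend on $a,b,A$ and on fixed symbols. They never depend on $u,J,\eps,S$ or $h$.

\begin{lemma}\label{basic}
Assume $H(\eps,S)$. Let $V=V'=u$ and $\varphi,\varphi'\in C_0^\infty(\R)$. Then
\begin{align}
\|P_\varphi V\|_{L^\infty_tL^2_x}+\|P_\varphi V\|_\infty&\lesssim\eps,\label{b0}\\
\|P_\varphi V\|_6&\lesssim S^{1/3}&&\text{if }0\notin\supp\varphi,\label{b1}\\
\|P_\varphi V\,P_{\varphi'}V'^h\|_2&\lesssim S&&\text{if }|\xi|\ne|\xi'|\text{ on }\supp\varphi\times\supp\varphi',\label{b2}\\
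\|\pa_x(P_\varphi V\,P_{\varphi'}V'^h)\|_2&\lesssim S&&\text{if }\xi\xi'<0\text{ on }\supp\varphi\times\supp\varphi'.\label{b3}
\end{align}
\end{lemma}
\begin{proof}
By a partition of unity we may assume that the supports are small neighborhoods of points $\xi,\xi'$. The first two bounds follow from those for $e$ and $Y$ by scaling and Bernstein's inequality.

In \eqref{b2} either factor may be conjugated. After scaling we can therefore assume $\xi=1$ and $-1<\xi'\le0$. If $|\xi'|<1-2\delta$ we use $Z$. Otherwise we use $X$, since $\varphi(\xi_1)\varphi'(\xi_2)/(\xi_1+\xi_2)$ is smooth. Finally, \eqref{b3} follows from $X$ if $\xi+\xi'=0$, and from \eqref{b2} if not.
\end{proof}

We call a set of real functions \emph{controlled} if \eqref{b0}--\eqref{b3} hold for all $V,V'$ in it. For $\xi\in\R^n$, let $\mu(\xi)$ be the largest number of coordinates having the same nonzero modulus.

\begin{lemma}\label{ml}
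Let $n\ge4$, and let $\xi\in\R^n$ have at least two nonzero coordinates. Suppose that $\fm$ is supported in a small neighborhood of $\xi$, that $\|\fm\|_\B\le1$, and that the entries of $\La_n$ are translates of functions in a controlled set. Then
\begin{equation}\label{mlb}
\|\La_n(\fm)\|_1\lesssim
\begin{cases}
\eps^{n-4}S^2&\text{if }\mu(\xi)\le n-2,\\
\eps^{n-5}S\,Y_*^{1/2}&\text{if }\mu(\xi)=n-1\ge4,\\
\eps^{n-6}Y_*&\text{if }\mu(\xi)=n\ge6 .
\end{cases}
\end{equation}
Here $Y_*\lesssim S^2$ is a bound for the sixth powers of the norms \eqref{b1} that occur. If $(n,\mu(\xi))$ is $(5,4)$ or $(6,6)$, and the $i$th and $j$th coordinates of $\xi$ are opposite and nonzero, then
\begin{equation}\label{null}
\|\La_n((\xi_i+\xi_j)\fm)\|_1\lesssim\eps S^2 .
\end{equation}
\end{lemma}
\begin{proof}
It is enough to bound products of translates of frequency localized factors. Order the moduli as $\la_1\ge\dots\ge\la_n$. In the first case $\la_1>\la_{n-1}$ and $\la_2>\la_n$, so \eqref{b2} applies to two disjoint pairs. In the second case we apply \eqref{b2} to one pair, which contains the exceptional frequency, and put three factors in $L^6$. In the third case six factors go in $L^6$.

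For \eqref{null} we apply \eqref{b3} to the pair $i,j$. We then use one pair as in \eqref{b2} if $n=5$, and three $L^6$ norms if $n=6$. In all cases the remaining factors go in $L^\infty$.
\end{proof}

We apply this lemma to symbols supported in fixed compact sets, by a finite partition of unity.

\section{The corrected densities}\label{dens}
Let $\M$ be the class of smooth, real, even, symmetric symbols $m(\xi_1,\xi_2)$ that are supported in $\{|\xi_1|,|\xi_2|\le3,\ |\Sigma|\le\kappa\}$ and depend only on $\Sigma$ in the square $[-\frac12,\frac12]^2$. Let $\M_0$ consist of those that vanish in this square.

\begin{proposition}\label{df}
There are constants $C_1,C_2,\eps_0$ with the following property. Assume $H(\eps,S)$ with $\eps\le\eps_0$, and let $m\in\M$ with $\|m\|_{C^{100}}\le1$. Then there are real functions $\rho\in C(J;L^1)$ and $j,R\in L^1(\R\times J)$, with spatial spectrum in $[-1,1]$, such that
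\[
\pa_t\rho+\pa_xj=R,\qquad \rho=\La_2(m;u)+\rho',\qquad j=\La_2(qm;u)+j',
\]
and
\begin{equation}\label{df1}
\|\rho'\|_{L^\infty_tL^1_x}\le C_1\eps^3,\qquad \|R\|_1\le C_2S^2 .
\end{equation}
If $m\in\M_0$, then in addition
\begin{equation}\label{df2}
\|g\|_{3/2}\le C_1S^{4/3},\qquad \|g\,P_{\le\kappa}u^h\|_1\le C_1S^2\qquad\text{for }g=\rho'\text{ and }g=j'.
\end{equation}
\end{proposition}

In the proof we pass to an equation with a truncated nonlinearity. Let $L\ge200/\kappa$ be a large power of $2$, and let $K_1=2^7$ and $K_2=2^7LK_1$. With $\Xi=(\xi_1-\xi_2)/2$, set
\[
\pi_K=\chi(\Sigma/K)\big(1-\chi(\Xi/LK)\big),\qquad
\pi=1-\pi_{K_1}-\big(1-\chi(\Sigma/K_1)\big)\pi_{K_2}.
\]
Thus $\pi=1$ for $|\Xi|\le LK_1/2$. On the set $|\Sigma|\le K_i/2$, the symbol $\pi$ is supported in $|\xi_1|,|\xi_2|\le2LK_i$. For a symmetric symbol $\fm$ in $n$ variables define
\[
\D\fm=\frac n2\operatorname{Sym}\big[(\xi_n+\xi_{n+1})\,\pi(\xi_n,\xi_{n+1})\,\fm(\xi_1,\dots,\xi_{n-1},\xi_n+\xi_{n+1})\big],
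\]
where $\operatorname{Sym}$ is the average over permutations. If $(\pa_t+\pa_xD_x^\al)U+\frac12\pa_x\La_2(\pi;U)=G$, then
\begin{equation}\label{der}
\pa_t\La_n(\fm;U)=-i\La_n(\Omega\fm;U)-i\La_{n+1}(\D\fm;U)+n\La_n(\fm;U,\dots,U,G).
\end{equation}
The next lemma, which is proved in the appendix, supplies the corrections.

\begin{lemma}\label{sym}
Let $m\in\M$ with $\|m\|_{C^{100}}\le1$. There are real, even, symmetric symbols $m_3,f_3\in\B^1$ and $m_4,f_4\in\B$, of norm $O(1)$ and supported in $\{|\Sigma|\le4\kappa,\ \max|\xi_i|\le K_2/2\}$, with the following properties.
\begin{enumerate}
\item[(a)] $\Sigma f_3-\Omega m_3=\D m$. We have $\max|\xi_i|\ge1/8$ on $\supp m_3$, and also on $\supp f_3$ if $m\in\M_0$.
\item[(b)] $\Sigma f_4-\Omega m_4-\D m_3$ is supported in a fixed compact set on which at least two coordinates are nonzero and $\mu\le2$. On the supports of $m_4$ and $f_4$ we have $\min|\xi_i|\ge10^{-3}$.
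\item[(c)] Suppose that $m$ is supported where $\big||\xi_1|-1\big|\le4\delta$. Let $g(\la)=m(\la,-\la)$ and $|\la-1|<1/10$. Then $f_3-\om'(\la)m_3$ equals $g(\la)/3$ at $(\la,-\la,0)$ and equals $0$ at $(\la,\la,-2\la)$. Near $(\la,\la,-\la,-\la)$,
\[
f_4-\om'(\xi_1)m_4\equiv\gamma(\xi_1)g'(\xi_1)+\gamma_0(\xi_1)g(\xi_1)
\]
modulo $\B_\loc$-combinations of linear forms that vanish on the line through this point. The function $\gamma_0$ is smooth and independent of $m$, and
\begin{equation}\label{gamma}
\gamma(\la)=\frac{\la^{-a}}6\Big(\frac1{2+a}-\frac1{2^{2+a}-2}\Big)>0 .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{df}]
For dyadic $M\ge1$ the solution $u_M$ satisfies $H(\eps_M,S_M)$, where $\eps_M=\eps M^{-b/2}$ and $S_M=SM^{-b}$. Suppose that $M$ is large, depending on $u$, $J$ and $S$. Then the conclusion holds for $u_M$ and all $m\in\M_0$ with $\rho'=j'=0$ and $R=-\La_2(m;u_M,\pa_x(u_M^2))$. Indeed, $u$ is smooth, so $\|R\|_1$ decays faster than any power of $M$.

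By downward induction it therefore suffices to prove the proposition for $u$, assuming it for all $u_M$ with $M\ge2$ and all $m\in\M_0$. We shall choose $C_1$, then $C_2$, and then $\eps_0\le(C_1+C_2)^{-1}$. Implicit constants in this proof are independent of $C_1$ and $C_2$.

\smallskip\noindent{\bf Step 1: the identities at frequency $M$.}
Let $(\rho,j,R)$ correspond to $u_M$ and $m\in\M_0$. By \eqref{b0}--\eqref{b2}, \eqref{df1}, \eqref{df2} and the bound $\|\rho'\|_\infty\lesssim C_1\eps_M^3$, we have
\[
\|\rho\|_{L^\infty_tL^1_x}\lesssim\eps_M^2,\qquad \|\rho\|_3^3+\|\rho\,(P_{\le\kappa}u_M^h)^2\|_1\lesssim S_M^2 .
\]
Let $\rho_M,j_M,R_M$ be the functions $M^\al\rho$, $M^{2\al}j$, $M^{1+2\al}R$ evaluated at $(Mx,M^{1+\al}t)$. Then $\pa_t\rho_M+\pa_xj_M=R_M$, and
\[
\rho_M=M^{-\al}\La_2(m(\cdot/M);u)+\rho_M',\qquad j_M=\La_2((qm)(\cdot/M);u)+j_M'.
\]
A change of variables gives, for $g=\rho_M'$ and $g=j_M'$,
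\begin{equation}\label{sc}
\begin{gathered}
\|\rho_M\|_{L^\infty_tL^1_x}\lesssim M^a\eps_M^2,\qquad
\|\rho_M\|_3^3+\|\rho_M(P_{\le\kappa M}u^h)^2\|_1\lesssim(M^aS_M)^2,\\
\|\rho_M'\|_{L^\infty_tL^1_x}\le C_1M^a\eps_M^3,\qquad \|R_M\|_1\le C_2M^aS_M^2,\\
\|g\|_{3/2}\le C_1(M^aS_M)^{4/3},\qquad \|g\,P_{\le\kappa M}u^h\|_1\le C_1(M^aS_M)^2 .
\end{gathered}
\end{equation}
Since $M^a\eps_M^2=\eps^2M^{-\theta}$ and $M^aS_M=SM^{-\theta}$, all these bounds are summable in $M$.

\smallskip\noindent{\bf Step 2: removing the high-high to low interactions.}
Let $p=(\chi(\Xi/2)-\chi(\Xi))\chi(\Sigma/\kappa)\in\M_0$. For any $N>0$,
\begin{equation}\label{part}
\sum_{M=2^iN,\ i\ge0}p(\cdot/M)=1-\chi(\Xi/N)\qquad\text{when }|\Sigma|\le\kappa N/2 .
\end{equation}
We have $q>3/2$ on $\supp p$, so the symbols $pq^{-k-1}$, $k\ge0$, are bounded in $C^{100}$. Let $\rho_{M,k},j_{M,k},R_{M,k}$ be the corresponding functions from Step 1. For $K\in\{K_1,K_2\}$ define
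\[
r_K=-\frac12\sum_{M\ge LK}\ \sum_{k\ge0}(D_x/M)^{k\al}P_{\le K}\,\rho_{M,k}.
\]
If $L$ is large, the kernel of $(D_x/M)^{k\al}P_{\le K}$ has $L^1$ norm $O(2^{-k})$. When we apply $\pa_t+\pa_xD_x^\al$, the quadratic main terms telescope in $k$. By \eqref{part} we obtain
\[
(\pa_t+\pa_xD_x^\al)r_K=\tfrac12\pa_x\La_2(\pi_K;u)+F_K'+F_K'' .
\]
Here $F_K'$ and $F_K''$ are given by the same double sum as $r_K$, with $\rho_{M,k}$ replaced by $R_{M,k}$ and by $\pa_x(D_x^\al\rho'_{M,k}-j'_{M,k})$ respectively.

For $M\ge LK$ the function $P_{\le100K}u$ is an average of translates of $P_{\le\kappa M}u$. Hence \eqref{sc} gives, for $V=u$,
\begin{gather}
\|r_K\|_{L^\infty_tL^1_x}+\|r_K\|_\infty\lesssim\eps^2,\qquad
\|r_K\|_3^3+\|r_K(P_{\le100K}V^h)^2\|_1\lesssim S^2,\label{r}\\
\|F_K'\|_1\lesssim C_2S^2,\qquad \|F_K''\|_{3/2}\lesssim C_1S^{4/3},\qquad
\|F_K''\,P_{\le100K}V^h\|_1\lesssim C_1S^2 .\label{F}
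\end{gather}

Put $r_1=r_{K_1}$ and $r_2=(1-P_{\le K_1})r_{K_2}$, and define $F_i',F_i''$ in the same way. These functions satisfy \eqref{r} and \eqref{F} with $K=K_i$. Let $r=r_1+r_2$ and $U=u+r$. By H\"older's inequality, \eqref{r} and \eqref{F} also hold for $V=r$ and $V=U$. In particular,
\begin{equation}\label{small}
\|r\|_6^6+\|r_i\,P_{\le100K_i}V^h\|_2^2\lesssim\eps^2S^2\qquad\text{for }V\in\{u,r\}.
\end{equation}
If $0\notin\supp\varphi$, then $\|r\,P_\varphi V^h\|_2\le\|r\|_3\|P_\varphi V\|_6\lesssim S$. Together with \eqref{small}, this shows that the set $\{u,r,U\}$ is controlled. Finally, $U$ solves the equation preceding \eqref{der} with
\[
G=\sum_{i=1,2}\Big(F_i'+F_i''+\tfrac12\pa_x\La_2(\pi;r_i,U+u)\Big).
\]

\smallskip\noindent{\bf Step 3: the density and the flux.}
Given $m\in\M$, put $m_2=m$ and $f_2=qm$, and set
\begin{equation}\label{rj}
\rho=\sum_{n=2}^4\La_n(m_n;U),\qquad j=\sum_{n=2}^4\La_n(f_n;U).
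\end{equation}
Then $\rho'=\La_2(m;r_1,U+u)+\La_3(m_3;U)+\La_4(m_4;U)$, and similarly for $j'$. By \eqref{b0} and \eqref{r}, $\|\rho'\|_{L^\infty_tL^1_x}\lesssim\eps^3$.

Now let $m\in\M_0$. We claim that $|\rho'|$ and $|j'|$ are bounded by averages of products $g_1g_2$ with
\[
\|g_1\|_2\lesssim S,\qquad\|g_2\|_6\lesssim S^{1/3},\qquad\|g_2P_{\le\kappa}u^h\|_2\lesssim S .
\]
For the quadratic term take $g_1=|r_1|^{1/2}|P_{\le10}(U+u)|$ and $g_2=|r_1|^{1/2}$, up to translations, and use \eqref{r}. In the cubic term the three moduli are not all equal, because $|\Sigma|\le4\kappa$, and the middle one exceeds $1/20$. We let $g_2$ be the middle factor and $g_1$ the product of the other two. In the quartic term all moduli are at least $10^{-3}$, and $g_2$ can be any factor. The claim implies \eqref{df2}. This fixes $C_1$.

\smallskip\noindent{\bf Step 4: the remainder.}
By \eqref{der} and Lemma \ref{sym}(a),
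\[
R=i\La_4(\Sigma f_4-\Omega m_4-\D m_3;U)-i\La_5(\D m_4;U)+\sum_{n=2}^4n\La_n(m_n;U,\dots,U,G).
\]
The first two terms are $O(S^2)$ in $L^1$ by Lemma \ref{ml}. For the second we use that $\mu\le4$ on $\supp\D m_4$, since $|\Sigma|\le4\kappa$ there and some modulus is at least $10^{-3}$.

The contribution of $F_i'$ is $O(C_2\eps S^2)$. For $F_i''$ we use the last bound in \eqref{F} if one of the other frequencies is less than $50K_i$ in modulus. Otherwise $n\ge3$, and we put $F_i''$ in $L^{3/2}$ and two other factors in $L^6$. Either way we obtain $O(C_1S^2)$.

It remains to consider forms with one factor $r_i$ and $n$ further factors, of moduli $\la_1\ge\dots\ge\la_n$.

\noindent{\bf Case 1:} $\la_{n-1}<50K_i$. We use \eqref{r} on the two lowest factors. By the support properties of $m$ and $\pi$, this case always occurs when $n=2$.

\noindent{\bf Case 2:} $\la_{n-1}\ge50K_i$ and $\la_1>\la_n$. We apply \eqref{b2} to the first and last factors. The second factor goes in $L^6$, and $r_i$ in $L^3$.

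\noindent{\bf Case 3:} $\la_1=\la_n\ge50K_i$. The $n$ frequencies have a sum of modulus at most $K_i+1$, so $n=4$. We put these four factors in $L^6$ and $r_i$ in $L^3$.

Each case gives $O(S^2)$. Therefore $\|R\|_1\lesssim(1+C_1+C_2\eps)S^2\lesssim(1+C_1)S^2$. This fixes $C_2$ and closes the induction.
\end{proof}

\section{The bilinear estimates}\label{bil}
In this section we show that the hypothesis $H(\eps,S)$ improves itself at frequency $1$. We decrease $\eps_0$ when necessary.

\begin{proposition}\label{prop1}
Assume $H(\eps,S)$ with $\eps\le\eps_0$. Then $X(u)+Y(u)\lesssim\eps^4+\eps S^2$.
\end{proposition}

The companion estimates are the following.

\begin{proposition}\label{prop2}
Under the same assumptions, $Z(u)\lesssim\eps^4+\eps^2S+\eps^{1/2}S^2$, and
\begin{equation}\label{mass}
\big|\,\|P_{\le1}u(t)\|_{L^2}^2-\|P_{\le1}u(0)\|_{L^2}^2\big|\lesssim\eps^3+S^2,\qquad t\in J .
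\end{equation}
\end{proposition}

Both proofs use the densities \eqref{rj}. Given two of them, $\rho$ and $\tilde\rho$, we differentiate $\iint_{x>y}\rho(x)\tilde\rho(y+h)\,dx\,dy$ in time and integrate over $J$. The densities are $O(\eps^2)$ in $L^\infty_tL^1_x$, so \eqref{df1} gives
\begin{equation}\label{mor}
\Big|\iint_{\R\times J}(j\tilde\rho^h-\rho\tilde\jmath^{\,h})\,dx\,dt\Big|\lesssim\eps^4+\eps^2S^2 .
\end{equation}
By \eqref{small}, it suffices to prove the bounds for $X,Y,Z$ with $U$ in place of $u$.

\begin{proof}[Proof of Proposition \ref{prop1}]
Let $\Psi=P_\phi U$. Let $m^{(1)}\in\M_0$ be the symbol with $\La_2(m^{(1)};U)=|\Psi|^2$, and let $m^{(2)}=qm^{(1)}$. In the notation of Lemma \ref{sym}(c), $g^{(1)}=\phi^2/2$ and $g^{(2)}=\om'g^{(1)}$. Two applications of \eqref{mor} give
\begin{equation}\label{mor2}
\iint\big(j^{(2)}\rho^{(1)h}-\rho^{(2)}j^{(1)h}-j^{(1)}\rho^{(2)h}+\rho^{(1)}j^{(2)h}\big)\,dx\,dt=O(\eps^4+\eps^2S^2).
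\end{equation}
We sort the left side by degree in $U$. Because of the integration in $x$, only a neighborhood of the hyperplane where the sum of all frequencies vanishes matters. We argue near each of its points.

\smallskip\noindent{\bf Degree 4.}
This term is $\iint\La_4\big((q(\xi_1,\xi_2)-q(\xi_3,\xi_4))^2;\Psi,\bar\Psi,\Psi^h,\bar\Psi^h\big)$. On the hyperplane put $y=\xi_1+\xi_4=-(\xi_2+\xi_3)$. Then
\[
q(\xi_1,\xi_2)-q(\xi_3,\xi_4)=\int_0^1\big[\om'(z_\tau+y)-\om'(z_\tau)\big]d\tau=y\,\tilde g(\xi),
\qquad z_\tau=(1-\tau)\xi_3-\tau\xi_4 .
\]
The function $\tilde g$ is smooth and equals $\om''(1)$ at $(1,-1,1,-1)$. On the frequency support, $\tilde g^2-\om''(1)^2$ agrees with an element of $\B$ of norm at most $C\delta$, where $C$ does not depend on $\delta$. Since $y^2=-(\xi_1+\xi_4)(\xi_2+\xi_3)$, the quartic term is at least
\[
\om''(1)^2\|\pa_x(\Psi\bar\Psi^h)\|_2^2-C\delta X(U).
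\]

The terms of degree $n$ at one of the points $x,x+h$ and of degree $2$ at the other have the symbol
\[
T_n(\xi,\eta)=m^{(1)}(\eta)\big[f_n^{(2)}(\xi)-q(\eta)m_n^{(2)}(\xi)\big]-m^{(2)}(\eta)\big[f_n^{(1)}(\xi)-q(\eta)m_n^{(1)}(\xi)\big],
\]
where $\xi\in\R^n$ and $\eta\in\R^2$.

\smallskip\noindent{\bf Degree 5.}
Points with $\mu\le3$ contribute $O(\eps S^2)$, by \eqref{mlb}. The three moduli in $\xi$ are never all equal. So if $\mu\ge4$, then $\mu=4$, $\eta=\pm(\la,-\la)$, and $\xi$ is a permutation of $(\la,-\la,0)$ or of $\pm(\la,\la,-2\la)$.

By Lemma \ref{sym}(c), $T_3$ vanishes along these lines. On the first it equals $(g^{(1)}g^{(2)}-g^{(2)}g^{(1)})/3$, and on the second both brackets are zero. The linear forms vanishing on such a line are spanned by the total sum and by the sums of two opposite coordinates. Multiples of the total sum integrate to zero. Since $T_3\in\B^1$, the bound \eqref{null} shows that the quintic terms are $O(\eps S^2)$.

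\smallskip\noindent{\bf Degree 6.}
Points with $\mu\le5$ contribute $O(\eps S^2)$. This covers all products of two cubic terms. For $T_4$, the points with $\mu=6$ lie on the twelve rays where $\eta$ is a permutation of $(\la,-\la)$ and $\xi$ is a permutation of $(\la,\la,-\la,-\la)$. Near them, modulo multiples of sums of opposite coordinates, Lemma \ref{sym}(c) shows that $T_4$ equals
\[
\gamma\big(g^{(1)}(g^{(2)})'-g^{(2)}(g^{(1)})'\big)=\tfrac14\gamma\,\om''\phi^4=\phi_1^6,
\qquad \phi_1=(\gamma\om''/4)^{1/6}\phi_0^2 .
\]
Here we used $\gamma>0$. Put $\Psi_1=P_{\phi_1}U$. The form $12|\Psi_1|^4|\Psi_1^h|^2$ can be written with a smooth symbol having the same values on these rays. By \eqref{mlb} and \eqref{null}, the sextic terms therefore equal
\[
12\iint\big(|\Psi_1|^4|\Psi_1^h|^2+|\Psi_1|^2|\Psi_1^h|^4\big)\,dx\,dt+O(\eps S^2).
\]

\smallskip\noindent{\bf Degrees 7 and 8.}
These are $O(\eps S^2)$ by \eqref{mlb}.

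\smallskip
We insert these facts in \eqref{mor2} and take the supremum over $h$. For $\delta$ small this gives $X(U)\lesssim\eps^4+\eps S^2$. Taking $h=0$ then gives the same bound for $\|\Psi_1\|_6^6$. It holds for $Y(U)$ as well, because $\phi_1>0$ on $\supp\phi_*$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop2}]
Let $\zeta$ be smooth, even and supported in $[-1,1]$, with $\zeta(0)=1$ and nonnegative inverse Fourier transform. Let $k\ge0$ be the kernel of the multiplier $\zeta(\xi/\delta')$, and put $\tilde m=\zeta(\Sigma/\delta')\chi(\xi_1)\chi(\xi_2)\in\M$. Since $\int\La_2(\tilde m;u)\,dx=\|P_{\le1}u\|_{L^2}^2$, the estimate \eqref{mass} follows from \eqref{df1}.

Let $W=P_{\le1}U$ and $\Psi_*=P_{\phi_*}U$. We apply \eqref{mor} to the densities with quadratic parts $|\Psi_*|^2$ and $\La_2(\tilde m;U)=k*W^2$. Set
\[
Z_0=\sup_h\iint|\Psi_*|^2\,(k*W^2)^h\,dx\,dt .
\]
Every Schwartz function is dominated by a summable combination of translates of $k$. As $W=P_{\le2}W$, this gives $Z(U)\lesssim Z_0$. By scaling it also shows that $|k'|$ is dominated by a combination of translates of $k$ of total mass $O(\delta')$.

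Consider the quartic term in \eqref{mor}. In the flux of $|\Psi_*|^2$ we replace $q$ by $\om'(1)$, with an error $O(\delta'Z_0)$. Near $\supp\chi$ the function $n=(\om'(1)-\om')^{1/2}$ is positive, even and in $\B^1_\loc$. Hence on $\supp\chi\times\supp\chi$,
\[
\om'(1)-q(\xi_1,\xi_2)=n(\xi_1)n(\xi_2)+\Sigma\,\fm(\xi_1,\xi_2)\qquad\text{with }\fm\in\B .
\]
The factor $\Sigma$ replaces $k$ by $-ik'$. So the quartic term is
\[
\iint|\Psi_*|^2\,\big(k*(P_nW)^2\big)^h\,dx\,dt+O(\delta'Z_0).
\]
Since $W$ is an average of translates of $P_nW$, the supremum of this integral over $h$ is at least $cZ_0$. The constant $c$ and the constant in $O(\delta'Z_0)$ do not depend on $\delta'$. We fix $\delta'$ so small that the error is absorbed.

In the terms of higher degree at least two frequencies are nonzero, and $\mu=5$ does not occur in degree $5$. By \eqref{mlb} these terms are $O(\eps S^2+SY_*^{1/2})$. Now apply Proposition \ref{prop1} to $u_\la$, for $\la$ in a fixed compact subset of $(0,\infty)$, and use \eqref{small}. This gives $Y_*\lesssim\eps^4+\eps S^2$. Therefore $Z_0\lesssim\eps^4+\eps^2S+\eps^{1/2}S^2$.
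\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}
By the symmetry $(x,t)\mapsto(-x,-t)$ it suffices to consider positive times. Fix $0<\sigma<s_*$ and take $b=1+2a-2\sigma$, so that $\theta=\al-2\sigma>0$. For $u_0\ne0$ define
\[
\E(N)=\|\min(1,N/D_x)^\sigma u_0\|_{L^2}^2,\qquad d(N)=N^{-1-2a}\E(N),\qquad \beta(N)=N^ad(N).
\]
Then $\|P_{\le N}u_0\|_{L^2}^2\le\E(N)$. The functions $\E(N)$ and $N^{2\sigma}/\E(N)$ are nondecreasing. For $N\ge1$ we have $\beta(N)\lesssim N^{-\theta}\|u_0\|_{H^{-\sigma}}^2$.

\begin{proposition}\label{boot}
Given $\nu>0$, there are constants $A,C_*,C$ with the following property. Let $u$ be a smooth solution on $J=[0,T]$, and let
\[
N\ge N_0=C\big((1+\|u_0\|_{H^{-\sigma}})^{4/a}+T^\nu\big).
\]
Then $2d(N)^{1/2}\le\eps_0$, the solution $u_N$ satisfies $H(2d(N)^{1/2},C_*d(N))$, and
\begin{equation}\label{ac}
\big|\,\|P_{\le N}u(t)\|_{L^2}^2-\|P_{\le N}u_0\|_{L^2}^2\big|\lesssim d(N)^{1/2}\E(N),\qquad t\in J .
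\end{equation}
\end{proposition}
\begin{proof}
Choose $A$ with $b(2A-9)/6\ge4+1/\nu$. We choose $C_*$ large, then $\eps_1\le\eps_0$ small, and then $C$ large. Let $d_1=d_2=d$ for $N\ge N_0$, and put
\[
d_1(N)=d(N_0)(N_0/N)^3,\qquad d_2(N)=d(N_0)(N_0/N)^A\qquad\text{for }N\le N_0 .
\]
Then $d_1\le d_2$ and $d_i(\la N)\le w(\la)d_i(N)$. For $C$ large we have $4d(N_0)\le\eps_1^2N_0^{-b/2}$. So the number $N_1$ defined by $4d_1(N_1)=\eps_1^2$ satisfies $N_0/N_1\ge N_0^{b/6}$.

Suppose that on a subinterval $[0,T']$ of $J$ we have
\begin{equation}\label{ba}
e(u_N)\le4d_1(N),\qquad Q(u_N)\le C_*^2d_2(N)^2\qquad\text{for all }N>0 .
\end{equation}
We show that both bounds improve by a factor of $2$.

For $N\ge N_1$ the solution $u_N$ satisfies $H(2d_1(N)^{1/2},C_*d_2(N))$, and the first parameter is at most $\eps_1$. Propositions \ref{prop1} and \ref{prop2} give
\[
Q(u_N)\lesssim(1+C_*+\eps_1^{1/2}C_*^2)\,d_2(N)^2 .
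\]
For $N\le N_1$, Bernstein's inequality gives
\begin{align*}
Q(u_N)&\lesssim TN^{1+\al}\big(e(u_{4N})^2+e(u_{4N})^3\big)
\lesssim TN_0^3(N_0/N)^9d(N_0)^2\\
&\le TN_0^3(N_1/N_0)^{2A-9}d_2(N)^2\le d_2(N)^2 .
\end{align*}
In both cases $Q(u_N)\le\frac12C_*^2d_2(N)^2$, by the choice of $C_*$ and $\eps_1$.

For $N\ge N_0$, the estimate \eqref{mass} applied to $u_N$ gives \eqref{ac} on $[0,T']$. Hence $e(u_N)\le2d(N)$. For $N\le N_0$ we use $\|P_{\le N}u\|_{L^2}\le\|P_{\le N_0}u\|_{L^2}$ to get $e(u_N)\le2d_1(N)$.

Since $u$ is smooth and $2A>9$, the suprema over $N$ of $e(u_N)/d_1(N)$ and $Q(u_N)/d_2(N)^2$ are finite and continuous in $T'$. At $T'=0$ they are at most $1$ and $0$ respectively. Hence \eqref{ba} holds on all of $J$.
\end{proof}

We record some consequences. Let $M\ge N_0$, $\fm\in\M_0$ and $\fm_M=\fm(\cdot/M)$. Apply Proposition \ref{df} to $u_M$ and $\fm/q$, and rescale as in \eqref{sc}. For a smooth bounded $\Phi(x)$ with $\Phi'\in L^3$ and for $0\le t'\le t\le T$ we obtain
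\begin{multline}\label{flux}
\Big|\int_{t'}^t\!\!\int\Phi'\La_2(\fm_M;u)-\Big[\int\Phi\,\La_2(\fm_M/q;u)\,dx\Big]_{t'}^t\Big|\\
\lesssim\beta(M)d(M)^{1/2}\|\Phi\|_{L^\infty}+\beta(M)^{4/3}(t-t')^{1/3}\|\Phi'\|_{L^3}.
\end{multline}
By \eqref{ac}, the bracket is $O(\beta(M)\|\Phi\|_{L^\infty})$.

First take $\Phi$ increasing, and $\La_2(\fm;u)=|P_\varphi u|^2$ with $\varphi$ of small support. After a partition of unity this gives the local smoothing estimate
\begin{equation}\label{ls}
\sup_{x_0}\int_0^T\!\!\int_{x_0}^{x_0+1}|P_{\varphi(\cdot/M)}u|^2\,dx\,dt\lesssim\beta(M)+T^{1/3}\beta(M)^{4/3}
\end{equation}
for every $\varphi\in C_0^\infty(\{0.9<|\xi|<2.9\})$.

Next let $\Phi$ have spectrum in $[-N,N]$, and let $K\ge\max(N_0,2N/\kappa)$. By \eqref{ivp} and \eqref{part},
\begin{multline}\label{test}
\int\Phi\,(u(t)-u(t'))\,dx=\int_{t'}^t\!\!\int\Big(u\,D_x^\al\Phi'+\tfrac12\Phi'\La_2(\chi(\Xi/K);u)\Big)\\
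+\frac12\sum_{M=2^iK}\int_{t'}^t\!\!\int\Phi'\La_2(p_M;u).
\end{multline}
The first term on the right is bounded by
\begin{equation}\label{first}
C_N(t-t')\|\Phi'\|_{L^2}\big(1+\|P_{\le4K}u\|_{L^\infty_tL^2_x}^2\big).
\end{equation}
Estimating the sum by \eqref{flux}, we find
\begin{equation}\label{time}
\Big|\int\Phi\,(u(t)-u(t'))\,dx\Big|\le C\big((t-t')K^{2\sigma}+K^{-\theta}\big)\big(\|\Phi\|_{L^\infty}+\|\Phi'\|_{L^2}\big),
\end{equation}
where $C$ depends on $N$, $T$ and a bound for $\|u_0\|_{H^{-\sigma}}$.

\begin{proof}[Proof of Theorem \ref{main}]
Choose $|s|<\sigma<s_*$.

(i) For $N\ge N_0$, the estimate \eqref{ac} gives
\begin{equation}\label{tail}
\|(1-P_{\le N})u(t)\|_{H^s}^2\lesssim\sum_{M=2^iN}M^{2s}\E(M)\lesssim\|(N+D_x)^su_0\|_{L^2}^2 .
\end{equation}
Also $\|P_{\le N_0}u(t)\|_{L^2}^2\lesssim\E(N_0)\lesssim N_0^{2|s|}\|u_0\|_{H^s}^2$. Since $|s|<1$, \eqref{apriori} follows.

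(ii) Let $u^n$ be smooth solutions whose data converge to $u_0$ in $H^s$, and fix $T$. The number $N_0$ can be taken independent of $n$. As $N\to\infty$, the functions $(1-P_{\le N})u^n$ tend to zero uniformly in $n$. This holds in $C([-T,T];H^s)$ by \eqref{tail}, and in $L^2_\loc(\R\times[-T,T])$ by \eqref{ls}. For fixed $N$, the functions $P_{\le N}u^n$ are bounded in $L^2$. They are also equicontinuous in time with values in $L^2$, by \eqref{time} with $K$ large.

By the Arzel\`a-Ascoli theorem and a diagonal argument, there are a subsequence and a limit $u$ such that $P_{\le N}u^n(t)\to P_{\le N}u(t)$ weakly in $L^2$ for every $N$, locally uniformly in $t$. These functions are band limited, so they also converge locally uniformly in $(x,t)$. The limit inherits the bounds above. Hence $u\in C(\R;H^s)$, it satisfies \eqref{apriori}, and $u^n\to u$ in $L^2_\loc(\R^2)$. We can therefore pass to the limit in the equation.

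(iii) Let $u_0\in H^\infty$, with smooth solution $v$, and let $u^n$ and $u$ be as in (ii). For fixed $N\ge N_0$, the quantities $\E(N)$ for $u^n(0)$ converge to $\E(N)$ for $u_0$, which is at most $\|u_0\|_{L^2}^2$. So \eqref{ac} gives
\begin{equation}\label{l2}
\limsup_n\sup_{|t|\le T}\|P_{\le N}u^n(t)\|_{L^2}^2\le\|u_0\|_{L^2}^2+CN^{-1/2-a}\|u_0\|_{L^2}^3 .
\end{equation}
It follows that $\|u(t)\|_{L^2}\le\|u_0\|_{L^2}=\|v(t)\|_{L^2}$.

We now use the classical weak-strong argument. Testing the equation for $u$ against $v$ gives $\frac d{dt}\int uv=\frac12\int v_x(u-v)^2$. Therefore
\[
\|u(t)-v(t)\|_{L^2}^2\le2\|u_0\|_{L^2}^2-2\int u(t)v(t)\,dx=-\int_0^t\!\!\int v_x(u-v)^2 ,
\]
and $u=v$ by Gronwall's inequality.

Next, $\|P_{\le N}v(t)\|_{L^2}\to\|u_0\|_{L^2}$ uniformly for $|t|\le T$. Together with \eqref{l2} and the weak convergence, this shows that
\[
\lim_{N\to\infty}\limsup_n\sup_{|t|\le T}\|P_{\le N}(u^n-v)(t)\|_{L^2}=0 .
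\]
By \eqref{tail}, $u^n\to v$ in $C([-T,T];H^s)$. The argument applies to every subsequence, so $u_0\in\G^s$.

Finally, let $O_k$ be the set of points of $H^s$ having a neighborhood whose smooth data generate a set of solutions of diameter less than $1/k$ in $C([-k,k];H^s)$. Each $O_k$ is open, and $\G^s=\bigcap_kO_k$. This set contains the dense set $H^\infty$.
\end{proof}

\section{Proofs of Theorems \ref{gwp} and \ref{ill}}\label{other}
\begin{proof}[Proof of Theorem \ref{gwp}]
By \cite[Theorem 1.1]{AL}, the IVP \eqref{ivp} is locally well-posed in $H^s$ for $s>-3a/4$. In particular, on a ball about the origin in $H^s$ and for some $T_0>0$, the smooth flow extends continuously with values in $C([-T_0,T_0];H^s)$. The exponent $s$ is subcritical, so by scaling the same holds on every ball, with $T_0$ depending on the radius. By \eqref{apriori}, finitely many iterations cover any bounded time interval. Hence $\G^s=H^s$.

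Herr's theorem \cite{H} is the following. For $s\ge s_0>-3a/4$, data in $H^{(s,\varpi)}$ have a solution in $C([-T_0,T_0];H^{(s,\varpi)})$, unique in a Bourgain space, where $T_0$ depends only on the $H^{(s_0,\varpi)}$ norm of the data. The solution depends analytically on the data.

To iterate this result we need an a priori bound in $H^{(s,\varpi)}$ for smooth solutions. In view of \eqref{apriori}, only the low frequencies remain to be estimated. Apply \eqref{time} with $t'=0$ and $\Phi=D_x^{-\varpi}P_{\le1}f$. Since $\varpi<1/2$, we have $\|\Phi\|_{L^\infty}+\|\Phi'\|_{L^2}\lesssim\|f\|_{L^2}$. By duality,
\[
\sup_{|t|\le T}\|D_x^{-\varpi}P_{\le1}(u(t)-u_0)\|_{L^2}\le C(T,\|u_0\|_{H^s}),
\]
as required. Finally, $F^s\subset H^{(s,\varpi)}$ because the Fourier transforms of elements of $F^s$ are in $H^1_\loc$, and hence locally bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ill}]
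By density we may assume $v_0\in H^\infty$. Let $\Theta\ne0$ be a real Schwartz function with spectrum in $[-\frac12,\frac12]$, and let $\Phi=\Theta^2$. Fix $\Gamma>0$, and let $u$ be the solution with datum
\[
u_0=v_0+\Gamma N^{\al/2}\Theta(x)\cos Nx .
\]
Since $s<-\al/2$, we have $u_0\to v_0$ in $H^s$ as $N\to\infty$. Constants below may depend on $v_0$ and $\Gamma$.

We use Section \ref{proof} with $T=1$, $\nu=1$ and $\theta=a/100$. Then $\|u_0\|_{H^{-\sigma}}\lesssim N^{\theta/2}$. Hence $N_0\lesssim N^{1/50}$, and $\beta(M)\lesssim(N/M)^\theta$ for $M\ge1$. Put $K=N^{1/2}$ and $\tau=K^{-\al+a/4}$. We take $t'=0$ in \eqref{test}, apply \eqref{flux} to each term of the sum, and average over $t\in[0,\tau]$. The following contributions tend to zero as $N\to\infty$.
\begin{itemize}
\item By \eqref{ac}, $\|P_{\le4K}u\|^2_{L^\infty_tL^2_x}\lesssim1+K^{\al-a/2}N^{3\theta/2}$. So \eqref{first} is $O(\tau+K^{-a/4}N^{3\theta/2})$.
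\item The errors in \eqref{flux} add up to $O(K^{-a/2}N^{3\theta/2}+\tau^{1/3}N^{4\theta/3})$.
\item By \eqref{ls}, the averages of the boundary terms at time $t$ add up to $O(\tau^{-1}K^{-\al}N^{4\theta/3})=O(K^{-a/4}N^{4\theta/3})$.
\end{itemize}
What remains is the boundary term at time $0$,
\[
-\frac12\int\Phi\,\La_2\big((1-\chi(\Xi/K))/q;u_0\big)\,dx .
\]
The smooth function $v_0$ contributes $o(1)$ to it. For the wave packet we have $q=(2+a)N^\al(1+O(1/N))$ at the relevant frequencies. Therefore
\[
\lim_{N\to\infty}\frac1\tau\int_0^\tau\!\!\int\Phi\,u\,dx\,dt=\int\Phi\,v_0\,dx-\frac{\Gamma^2}{4(2+a)}\int\Theta^4\,dx .
\]
Since $\Phi\in H^{-s}$ and $\tau\to0$, the theorem follows by taking first $\Gamma$ and then $N$ large.
\end{proof}

\section{Appendix: The symbols of the corrections}\label{app}
\begin{proof}[Proof of Lemma \ref{sym}]
The equations in (a) and (b) are linear. They are invariant under permutations and under $\xi\mapsto-\xi$, and so are the properties in (c). We may therefore solve them in separate regions, patch the solutions with a smooth partition of unity, and average over these symmetries. We also multiply the solutions by a cutoff equal to $1$ on the support of the right side, which gives the stated support properties. The smallness required of $\kappa$ will depend only on $a$.

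\smallskip\noindent{\bf The cubic symbols.}
The symbol $G_3=\D m$ is smooth, odd and symmetric. It is supported in $\{|\Sigma|\le\kappa,\ \max|\xi_i|\le2LK_1\}$. We work in $\{|\Sigma|\le2\kappa,\ \max|\xi_i|\le3LK_1\}$.

\smallskip\noindent{\bf Case 1:} $\max|\xi_i|\le1/4$.
Let $m_0(\Sigma)$ be the value of $m$ in $[-\frac12,\frac12]^2$. Then $G_3=\frac23\Sigma m_0(\Sigma)$. We take $m_3=0$ and $f_3=\frac23m_0(\Sigma)$.

\smallskip\noindent{\bf Case 2:} $\max|\xi_i|\ge1/8$ and $|\xi_3|\le1/100$.
Then $\xi_1$ and $\xi_2$ have opposite signs and moduli greater than $1/10$. Being odd and symmetric, $G_3$ vanishes at the points $(\la,-\la,0)$. Hence $G_3=(\xi_1+\xi_2)A_1+\xi_3A_2$ with $A_1,A_2$ smooth. Also $\Omega=(\xi_1+\xi_2)q+\xi_3|\xi_3|^\al$, where $q=q(\xi_1,\xi_2)\ge\om'(1/10)>|\xi_3|^\al$. We take
\begin{equation}\label{m3}
m_3=\frac{A_2-A_1}{q-|\xi_3|^\al},\qquad f_3=A_1+qm_3 .
\end{equation}

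\smallskip\noindent{\bf Case 3:} $\max|\xi_i|\ge1/8$ and $\min|\xi_i|\ge1/200$.
On $\Sigma=0$ we have the resonance bound $|\Omega|\gtrsim\max|\xi_i|^\al\min|\xi_i|$. Let $v=\om'(\frac14\sum|\xi_i|)$. Then $\Omega-v\Sigma\ne0$ in our region if $\kappa$ is small. We take
\[
m_3=-\frac{G_3}{\Omega-v\Sigma},\qquad f_3=vm_3 .
\]
This proves (a).

\smallskip\noindent{\bf The quartic symbols.}
The symbol $G_4=\D m_3$ is odd, symmetric and compactly supported. On its support $|\Sigma|\le2\kappa$, the second largest modulus exceeds $1/50$, and at least two moduli are at most $3LK_1$. A point of the support with $\mu\ge3$ is within $2\kappa$ of the line through $(1,1,1,-3)$ or through $(1,1,-1,-1)$, up to permutations. It therefore suffices to solve $\Sigma f_4-\Omega m_4=G_4$ in narrow cones about these lines. There all moduli are comparable, so the solutions can be cut off to $10^{-3}\le|\xi_i|\le20LK_1$.

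\smallskip\noindent{\bf Case 4:} the cone about $(1,1,1,-3)$.
Here $\Omega\ne0$. We take $m_4=-G_4/\Omega$ and $f_4=0$.

\smallskip\noindent{\bf Case 5:} the cone about $(1,1,-1,-1)$.
By \eqref{m3}, the only terms of $G_4$ that are not smooth here are smooth multiples of $z/(q-|z|^\al)$, where $z$ is a sum of two frequencies of opposite signs. Because of the factor $z$, they have two derivatives in $\B_\loc$. So $G_4\in\B^2_\loc$ in the cone. Write
\[
\xi=(\la+y_1,\ \la-y_1,\ -\la+y_2,\ -\la-y_2+\Sigma).
\]
If $\Sigma=0$ and $y_1=\pm y_2$, then $-\xi$ is a permutation of $\xi$, so both $G_4$ and $\Omega$ vanish. Taylor's formula, first in $\Sigma$ and then in $y_1\pm y_2$, gives
\[
G_4=\Sigma E+(y_1^2-y_2^2)E',\qquad \Omega=\Sigma\tilde q+(y_1^2-y_2^2)\tilde q' .
\]
Here $E\in\B^1_\loc$ and $E'\in\B_\loc$. The functions $\tilde q$ and $\tilde q'$ are smooth and homogeneous, and equal $\om'(\la)$ and $\om''(\la)$ on the axis. Thus $\tilde q'\ne0$ in a narrow cone, and we take
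\[
m_4=-E'/\tilde q',\qquad f_4=E+\tilde qm_4 .
\]
This proves (b). It also shows that $f_4-\om'(\xi_1)m_4$ is congruent, in the sense of (c), to the restriction of $E$ to the axis. On the axis we have $dG_4=E\,d\Sigma$.

\smallskip\noindent{\bf The values in (c).}
In the following computations $\pi=1$. Since $m$ is even and symmetric,
\[
m(\xi_1,\xi_2)=g\big(\tfrac{\xi_1-\xi_2}2\big)+O(\Sigma^2).
\]
We have $G_3(\xi_1,\xi_2,0)=\frac13(\xi_1+\xi_2)m(\xi_1,\xi_2)$, and
\begin{align*}
G_3(\la,-\la,z)&=\tfrac13\big[(z-\la)g(\la-\tfrac z2)+(z+\la)g(\la+\tfrac z2)\big]+O(z^2)\\
&=\tfrac z3(2g+\la g')+O(z^2).
\end{align*}
So at $(\la,-\la,0)$ we get $A_1=g/3$ and $A_2=(2g+\la g')/3$. By \eqref{m3},
\[
f_3-\om'm_3=\frac g3,\qquad m_3=\frac{g+\la g'}{3\om'}\qquad\text{at }(\la,-\la,0).
\]
At $(\la,\la,-2\la)$ we have $v=\om'(\la)$, and hence $f_3-\om'm_3=0$.

Now let $x,y$ be close to $\la$, and put $\Delta(y)=\om(2y)-2\om(y)=(2^{2+a}-2)y^{2+a}$. At the point $(x,x,-2y)$, up to errors $O((x-y)^2)$, we have $G_3=\frac23(x-2y)g(y)$ and $\Omega-v\Sigma=-\Delta(y)$. Hence
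\[
h(x,y):=y\,m_3(x,x,-2y)=\frac{2y(x-2y)g(y)}{3\Delta(y)}+O((x-y)^2).
\]
Summing over the six pairs in the definition of $\D m_3$, we find
\[
G_4(x,x,-y,-y)=\tfrac12\big(h(y,x)-h(x,y)\big)+(x-y)\,m_3(x,-y,x-y).
\]
Divide by $\Sigma=2(x-y)$ and let $x,y\to\la$. This gives
\[
E=\tfrac14(\pa_2h-\pa_1h)(\la,\la)+\tfrac12m_3(\la,-\la,0)
=\frac\la6\Big(\frac1{\om'(\la)}-\frac\la{\Delta(\la)}\Big)g'(\la)+\gamma_0(\la)g(\la),
\]
with $\gamma_0$ smooth and independent of $m$. The coefficient of $g'$ is the function \eqref{gamma}. It is positive because $2^{2+a}-2-(2+a)$ vanishes at $a=0$ and is strictly increasing.
\end{proof}

\end{document}
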